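\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\cc}{\boldsymbol{c}}
\newcommand{\dd}{\boldsymbol{d}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\lo}{\boldsymbol{\ell}}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\ww}{\boldsymbol{w}}
\newcommand{\xx}{\boldsymbol{x}}
\newcommand{\yy}{\boldsymbol{y}}
\newcommand{\zz}{\boldsymbol{z}}
\newcommand{\cchi}{\boldsymbol{\chi}}
\newcommand{\xxi}{\boldsymbol{\xi}}
\newcommand{\pphi}{\boldsymbol{\phi}}
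\newcommand{\zzeta}{\boldsymbol{\zeta}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\zero}{\boldsymbol{0}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\polylog}{polylog}
\SetKwProg{Proc}{procedure}{}{}
\SetKwProg{Globals}{global variables}{}{}
\SetKwFor{Rep}{repeat}{times}{}
\DontPrintSemicolon

\title{Balancing One Edge at a Time:\\
A Short Proof of Sparse Maxflow Faster Than Goldberg-Rao}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that, for every fixed integer $r\ge1$, an exact maximum
flow in a directed graph with $m$ edges and integer capacities at most $U$ can
be found in $\Ot(m^{1+1/r}\log U)$ time. The case $r=3$ implies the
$\Ot(m^{\frac32-\frac1{328}}\log U)$ bound of [Gao-Liu-Peng FOCS '21].

The algorithm repeatedly finds a cut across which the current flow is
unbalanced, and rescales the flow on one random edge. It needs no interior point
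method, and no dynamic expander decomposition, Schur complement or distance
oracle. Apart from flow rounding, its only outside tools are two static
approximation algorithms for undirected graphs, both known since 2016.
\end{abstract}

\section{Introduction}

In the maxflow problem we are given a directed graph with edge capacities, and
must send as much flow as they allow from a vertex $s$ to a vertex $t$. On sparse
graphs, the $\Ot(m^{3/2}\log U)$ bound of Goldberg-Rao~\cite{GR98} stood until
Gao-Liu-Peng~\cite{GLP21} lowered the exponent to $\frac32-\frac1{328}$. This
paper gives a short proof of their theorem, in the following stronger form.

\begin{theorem}\label{thm:main}
Fix an integer $r\ge1$. There is a randomized algorithm that, given a directed
graph with $m$ edges, integer capacities in $[1,U]$ and vertices $s,t$, returns a
maximum $s$-$t$ flow, and with high probability runs in $\Ot(m^{1+1/r}\log U)$
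time.
\end{theorem}

Since $\frac43<\frac32-\frac1{328}$, taking $r=3$ gives Theorem~1
of~\cite{GLP21}. The runtime itself is not new, as $m^{1+o(1)}\log U$ is
known~\cite{CKL22}. What is new is the proof. To our knowledge, every earlier
proof of an exponent below $3/2$ for sparse capacitated graphs relies on a data
structure that approximates a graph while its edge weights move in both
directions, and most of the work lies in that data structure. We show that one
can do without it.

\subsection{Key Algorithmic Pieces}

We keep a positive vector $\xx$ on the edges that obeys the capacities but not
flow conservation, and move it towards a circulation. There are three pieces.

\paragraph{Locating unbalanced cuts.}
Candidate cuts are read off a shallow tree, a hierarchical congestion
approximator. When some entries of $\xx$ change, we rerun the static construction
on the root paths of the affected vertices. Old weight is never removed from the
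tree, so its weights may be far too large.

\paragraph{Steps that change one edge.}
Given an unbalanced cut, we sample one edge and multiply its flow by a factor
close to $1$. A short potential argument shows that $\Ot(m)$ such steps suffice.
There are no vertex potentials, and hence no need to detect the edges whose values
have drifted.

\paragraph{Averaging away stale weights.}
Because its weights are too large, the tree may miss an unbalanced cut. We show
that if it reports nothing after each of $O(\log m)$ consecutive rebuilds, then a
geometrically weighted average of the corresponding vectors $\xx$ is balanced. One
undirected flow computation turns this average into a circulation.

\subsection{Heuristic Runtime Calculation}

Group the $\Ot(m)$ steps into nested batches of sizes $1,k,\dots,k^r$, where
$k\approx m^{1/r}$. A batch of size $k^i$ changes at most $k^i$ edges, so its tree
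can be brought up to date in $\Ot(k^i)$ time. This is done once per sub-batch, that
is, once every $k^{i-1}$ steps. Each of the $r$ levels thus costs $\Ot(k)$ per step,
and the total is $\Ot(mk)$. The loss in approximation and the repetitions needed for
averaging add a polylogarithmic factor per level.

\subsection{Related Work and Discussion}

\paragraph{Maxflow algorithms.}
The algorithm of \cite{GLP21} runs an interior point method (IPM) on top of dynamic
Schur complements and heavy hitter sketches. It was improved in~\cite{BGJ22} and
extended to costs in~\cite{AMV21}. Almost-linear time was reached in~\cite{CKL22} by
an $\ell_1$ IPM with a dynamic min-ratio cycle data structure, and
\cite{KMPS26} gives a simpler such structure based on a fully dynamic distance
oracle. The dual IPM of~\cite{BCK24} uses min-ratio cuts instead, found with a fully
dynamic expander hierarchy for capacitated graphs.

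\paragraph{Balancing.}
The closest work, and the simplest earlier route that we know, is that of
Li-Wice~\cite{LW26}, which builds on Li~\cite{Li26}. They replace the IPM by a loop
that shifts vertex potentials across unbalanced cuts, and finish with an algorithm
for balanced graphs~\cite{EMPS16}. We share with them the goal of balancing all
cuts, the rule that $1/x_e$ should move additively across a cut, and the outer loop
on residual graphs. Their loop calls the data structure of
\cite[Theorem~5.4]{BCK24} as a black box, both to find cuts and to detect changed
edges. Our steps and our averaging argument remove the need for that theorem, and
what replaces it is proved in full in Section~\ref{sec:trees}. The algorithms
of~\cite{BCK24,KMPS26} do more than ours, as they are deterministic and handle
costs.

\paragraph{Dynamic trees for cuts.}
Rebuilding a congestion approximator on the root paths of new edges is the
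technique behind the incremental tree flow sparsifier in Goranci's thesis
\cite[Section~6.6]{Gor19}; see also~\cite{CGH20}. We add signed samplers to it, and
use it although our weights also decrease. Rebuilding a level logarithmically many
times before blaming the level above is the idea of the rebuilding game
in~\cite{CKL22}. Lemma~\ref{lem:average} can be read as a constructive counterpart
of that game.

\paragraph{Sampled updates.}
Replacing a dense multiplicative update by one sampled coordinate goes back to
Grigoriadis-Khachiyan~\cite{GK95}. Up to an additive constant, our potential is the
Itakura-Saito divergence familiar from mirror descent.

\subsection{General Notation and Conventions}

Vectors are bold. Inequalities, absolute values and the product $\circ$ act
entrywise. We write $\one_S$ for the indicator vector of $S$, and
$\dd(S)=\sum_{v\in S}d_v$. The notation $\Ot(\cdot)$ hides factors polylogarithmic
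in $m$, which may depend on the constant $r$. High probability means at least
$1-m^{-10}$. We assume that $U\ge2$ and that $m$ exceeds a large constant. As
in~\cite{GLP21}, arithmetic is treated as exact.

\subsection{Organization of Paper}

Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelim} states
the results that we import. Section~\ref{sec:trees} builds the tree.
Section~\ref{sec:batch} uses it to find a circulation that approximately obeys
given bounds, and Section~\ref{sec:main} deduces Theorem~\ref{thm:main}.
Appendix~\ref{app:var} lists the parameters.

\section{Overview of Approach}\label{sec:overview}

After standard reductions, we are given bounds $\zero<\lo\le\cc$ and promised that
some circulation $\xx^*$ lies between them. It is enough to find a circulation
between $\lo/2$ and $3\cc/2$.

\subsection{Overview of a Step}

Suppose that $\xx$ sends noticeably more flow out of a set $S$ than into it. Pick an
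edge $e$ crossing the cut with probability proportional to $x_e$. Multiply $1/x_e$
by $1+\eps/2$ if $e$ leaves $S$, and by $1-\eps/2$ if $e$ enters $S$. In expectation,
$1/x_e$ rises by the same amount on all leaving edges, and falls by that amount on
all entering edges. As $\xx^*$ is a circulation, $\sum_e x^*_e/x_e$ is unchanged in
expectation. On the other hand $\sum_e\ln x_e$ falls, since a leaving edge is the
likelier choice. The sum of these two quantities can fall by only $O(m\log m)$ in
total.

\subsection{Overview of Handling of Stale Weights}

Suppose that a tree is built for $\xx^{(j-1)}$, is then updated without removing any
weight, and reports no unbalanced cut once we reach $\xx^{(j)}$. This only shows
that the imbalance of $\xx^{(j)}$ is small compared with $\xx^{(j-1)}+\xx^{(j)}$,
which says little if some entries have dropped sharply. So we rebuild and continue.
If the same thing happens for $j=1,\dots,L$, then the imbalance of
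$\zz=\sum_j2^j\xx^{(j)}$ is small compared with
\[
\sum_{j=1}^L2^j\bigl(\xx^{(j-1)}+\xx^{(j)}\bigr)\le2\xx^{(0)}+3\zz .
\]
All entries lie in a polynomial range, so for $L=O(\log m)$ the term $\xx^{(0)}$ is
dominated by $\zz$. Thus $\zz$ is balanced with respect to itself, even if none of
the $\xx^{(j)}$ is.

\section{Preliminaries: Flows and Congestion Approximators}\label{sec:prelim}

Graphs may have parallel edges but no loops. The incidence matrix $\mB$ of a directed
graph $G=(V,E)$ is given by $(\mB\yy)_e=y_a-y_b$ for $e=(a,b)$. A \emph{demand} is a
vector on the vertices with sum zero. A vector $\pphi\in\R^E$, of either sign,
\emph{routes} the demand $\mB^\top\pphi$, and is a \emph{circulation} if this demand
is zero. For $\uu\in\R^E_{\ge0}$, a demand is \emph{$\uu$-routable} if it is routed by
some $\pphi$ with $|\pphi|\le\uu$. This notion ignores edge directions. It is also
linear: if each $\dd^{(j)}$ is $\uu^{(j)}$-routable and $p_j\ge0$, then
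$\sum_jp_j\dd^{(j)}$ is $\sum_jp_j\uu^{(j)}$-routable.

We import two static results on undirected graphs.

\begin{theorem}[\cite{RST14,She13,Pen16}]\label{thm:static}
Fix a constant $C$. Let $H$ be a connected undirected graph on a vertex set $W$,
with at most $N$ edges and positive weights $\ww$ that are within a factor $N^C$ of
each other. Each of the following can be done in $N\polylog N$ time, with failure
probability at most $N^{-C}$.
\begin{enumerate}
\item[(a)] Compute a rooted tree $R$ of depth $h\le\polylog N$ with leaf set $W$ and
the following property. For an edge $q$ of $R$, let $W_q\subsetneq W$ be the set of
leaves below $q$, and let $w_q$ be the total weight of the edges of $H$ with exactly
one end in $W_q$. Then every demand $\dd$ with $|\dd(W_q)|\le w_q$ for all $q$ is
$\alpha\ww$-routable in $H$, where $1\le\alpha\le\polylog N$.
\item[(b)] Given a $\ww$-routable demand, compute a flow $\pphi$ that routes it with
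$|\pphi|\le2\ww$.
\end{enumerate}
\end{theorem}

Part (a) is the decomposition of R\"acke-Shah-T\"aubig with Peng's runtime. See
\cite[Theorem~3.2]{LNPS23} for this formulation, and \cite{LRW25} for another
construction. Part (b) is approximate undirected maxflow. The sources measure time
and error in terms of the size of $H$. To get the form above, attach $N$ pendant
vertices to $H$ and delete them from the output. They carry no demand, and deleting
them does not increase any $w_q$. If a run of (a) exceeds its bound on time or depth,
we replace its output by a star, so only the routing property can fail. We will
always have $N\le m^2$, so we fix common values $\alpha,h=\Ot(1)$.

We also use the rounding of flows by cycle cancelling with dynamic
trees~\cite{ST83}.

\begin{lemma}[Flow rounding, \cite{KP15}]\label{lem:round}
Given a circulation $\ff$ on $m$ edges and an edge $e_0$, one can find in $\Ot(m)$
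time an integral circulation $\ff'$ with
$\lfloor\ff\rfloor\le\ff'\le\lceil\ff\rceil$ and $f'_{e_0}\ge f_{e_0}$.
\end{lemma}

In Sections~\ref{sec:trees} and~\ref{sec:batch}, $G=(V,E)$ is a weakly connected
directed graph with at most $m$ edges, and $\zero<\lo\le\cc$ are vectors in $\R^E$
with $\max_ec_e/\min_e\ell_e\le\Lambda$, where $2\le\Lambda\le m^{O(1)}$. A
\emph{state} is any vector $\xx$ with $\lo\le\xx\le\cc$.

\section{Cut Trees for Locating and Sampling Unbalanced Cuts}\label{sec:trees}

Let $T$ be a rooted tree whose nodes include $V$, with edges directed towards the
root. For an edge $g$ of $T$, let $V_g$ be the set of vertices of $G$ below $g$, and
let $\cchi^g=\mB\one_{V_g}$. This vector is $1$ on edges leaving $V_g$, $-1$ on edges
entering it, and $0$ elsewhere.

\begin{definition}[Cut tree]\label{def:tree}
$T$ is a \emph{cut tree for} $\xx\in\R^E_{\ge0}$ if each edge $g$ of $T$ stores a
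weight $w_g\ge0$, the net flow $\rho_g=(\cchi^g)^\top\xx$, and a sampler for a random
vector $\xxi^g\in[-1,1]^E$ that has at most one nonzero entry and satisfies
\begin{equation}\label{eq:sampler}
w_g\,\E[\xxi^g]=\cchi^g\circ\xx .
\end{equation}
The cut tree has \emph{quality} $\uu\in\R^E$ if $\uu\ge\xx$ and every demand supported
on $V$ that is $\ww$-routable in $T$ is $\uu$-routable in $G$. Given
$\eps\in(0,1)$, an edge $g$ is \emph{unbalanced} if $|\rho_g|>\eps w_g$.
\end{definition}

A flow in $T$ that routes $\dd$ must put $\dd(V_g)$ on $g$. So $\dd$ is
$\ww$-routable in $T$ exactly when $|\dd(V_g)|\le w_g$ for all $g$. Let $T_0$ be a
star on $V$ with all $w_g$, $\rho_g$ and $\xxi^g$ equal to zero. It is a cut tree for
$\zero$, and has quality $\zero$.

\begin{theorem}\label{thm:tree}
There is a data structure that holds a cut tree $T$ for a vector $\xx$, starts with
$T=T_0$, and supports the following operations, provided that at most $r$ refreshes
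are in effect at any time.
\begin{itemize}
\item $\textsc{Refresh}(\xx',D)$. The input is a set $D\subseteq E$ and the values on
$D$ of $\xx$ and of a state $\xx'$ that agrees with $\xx$ outside $D$. Turns $T$ into
a cut tree $T'$ for $\xx'$. If $T$ has quality $\uu$, then $T'$ has quality
$\alpha(2\uu+\xx')$, except with probability $m^{-2}$.
Runtime: $\Ot(|D|+m^{1/r})$.
\item $\textsc{Undo}()$. Reverts the latest refresh in effect. Runtime: that of the
refresh.
\item $\textsc{Locate}()$. Returns an unbalanced edge, or reports that there is none.
Runtime: $\Ot(1)$.
\item $\textsc{Sample}(g)$. Draws $\xxi^g$ with fresh randomness. Runtime: $\Ot(1)$.
\end{itemize}
\end{theorem}

The pseudocode is in Algorithm~\ref{alg:refresh}. It treats the change on an edge of
$D$ as a new parallel edge that carries the signed flow $x'_e-x_e$.

\begin{algorithm}[ht]
\caption{Refreshing a cut tree $T$ for $\xx$. Nothing is done if
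$D=\emptyset$.\label{alg:refresh}}
\Proc{$\textsc{Refresh}(\xx',D)$}{
 Let $K$ be the union of the paths in $T$ from the endpoints of $D$ to the root, and
 let $W$ be its node set.\;
 For $e\in D$, set $w_e=x_e+x'_e$, \ $\rho_e=x'_e-x_e$, \ and
 $\xxi^e=(\rho_e/w_e)\one_{\{e\}}$.\;
 Let $H$ be the graph on $W$ with edges $E(K)\cup D$ and weights $\ww$.\;
 Compute $R$, with new inner nodes, by applying Theorem~\ref{thm:static}(a) to the
 edges of $H$ of positive weight, with $N=\max\{|E(H)|,\lceil m^{1/r}\rceil\}$.\;
 \For{each edge $q$ of $R$}{
  For $g\in E(H)$, let $\sigma_{qg}$ be $1$ if $g$ leaves $W_q$, $-1$ if $g$ enters
  $W_q$, and $0$ otherwise.\;
  Set $w_q=\sum_g|\sigma_{qg}|w_g$ and $\rho_q=\sum_g\sigma_{qg}\rho_g$.\;
  Define the sampler of $q$: pick $g$ with probability $|\sigma_{qg}|w_g/w_q$, and
  return $\sigma_{qg}\xxi^g$.\;
 }
 Obtain $T'$ from $T$ by removing $E(K)$ and adding $R$. Its root is the root of $R$.\;
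}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
The case $D=\emptyset$ is trivial, so assume $D\ne\emptyset$. We check
Definition~\ref{def:tree}, then the quality, then the runtime.

\paragraph{Correctness.}
Removing $E(K)$ leaves one subtree hanging from each node of $W$, and these nodes are
the leaves of $R$. So $T'$ is a tree. If $g$ is an edge of $T$ outside $K$, then $V_g$
is unchanged and contains no endpoint of $D$. Hence
$\cchi^g\circ\xx=\cchi^g\circ\xx'$, and the data stored at $g$ remain valid.

Now let $q$ be an edge of $R$. Let $o$ be the root of $T$, and for $a\in V$ let
$\pi(a)$ be the first node of $W$ on the path in $T$ from $a$ to $o$. Then $a\in V_q$
if and only if $\pi(a)\in W_q$. The edges $g\in E(K)$ with $a\in V_g$ form the path
from $\pi(a)$ to $o$, and $\sigma_{qg}$ telescopes along this path. Therefore
\[
\sum_{g\in E(K)}\sigma_{qg}\one_{V_g}(a)=\one_{W_q}(\pi(a))-\one_{W_q}(o)
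=\one_{V_q}(a)-\one_{W_q}(o).
\]
Since $\mB$ sends constant vectors to zero,
$\sum_{g\in E(K)}\sigma_{qg}\cchi^g=\cchi^q$. For $e\in D$ both endpoints lie in $W$,
so $\sigma_{qe}=\chi^q_e$. Using \eqref{eq:sampler} for $T$, we get
\[
w_q\,\E[\xxi^q]=\sum_{g\in E(H)}\sigma_{qg}w_g\,\E[\xxi^g]
=\cchi^q\circ\xx+\cchi^q\circ(\xx'-\xx)=\cchi^q\circ\xx' .
\]
For each $g\in E(H)$ the entries of $w_g\E[\xxi^g]$ sum to $\rho_g$. Summing the
entries in the last display thus gives $\rho_q=(\cchi^q)^\top\xx'$. Finally, $\xxi^q$
has at most one nonzero entry, of size at most $1$, because each $\xxi^g$ does.

\paragraph{Quality.}
Suppose that Theorem~\ref{thm:static}(a) succeeds, and let $\pphi$ route a demand
$\dd$ supported on $V$ in $T'$, with $|\pphi|\le\ww$. The part of $\pphi$ on $R$ routes
a demand $\dd'$. It is supported on $W$, as the inner nodes of $R$ have no demand and
no other edges. Also $|\dd'(W_q)|=|\phi_q|\le w_q$ for all $q$. So we may replace this
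part by a flow in $H$ bounded by $\alpha\ww$.

We now have a flow bounded by $\alpha\ww$ that routes $\dd$ on the edges
$E(T)\cup D$. Its part on $D$ is a flow in $G$ bounded by $\alpha(\xx+\xx')$. Its part
on $T$ routes the remaining demand, which is supported on $V$ and hence is
$\alpha\uu$-routable in $G$. As $\xx\le\uu$, the demand $\dd$ is
$\alpha(2\uu+\xx')$-routable.

\paragraph{Runtime.}
A refresh adds at most $h$ to the depth. So the depth is always $\Ot(1)$, and $H$ has
$\Ot(|D|)$ edges. An edge $g$ of $H$ has $\sigma_{qg}\ne0$ only for the at most $2h$
edges $q$ on its path in $R$. We can therefore list all nonzero $\sigma_{qg}$, and
store for each $q$ the prefix sums of its sampling probabilities, in $\Ot(|D|)$ time.

It remains to check the hypotheses of Theorem~\ref{thm:static}. If $T=T_0$, then
$D=E$, which connects $W=V$. In that case all edges of $T_0$ are removed. Every edge
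created by a refresh has weight at least $\min_e\ell_e$, so in all other cases $K$
connects $W$ with positive weights. A refresh turns a total weight of $w(T)$ into at
most $w(T)+2h(w(T)+2m\max_ec_e)$, so all weights are $\Ot(m\max_ec_e)$. As
$N\ge m^{1/r}$, a large enough constant $C$ covers the ratio of the weights and gives
$N^{-C}\le m^{-2}$.

Removed edges stay in memory with their data, so \textsc{Undo} just reverses the
changes. \textsc{Sample} makes at most $r$ nested binary searches, one for each
refresh in effect. For \textsc{Locate}, we keep the unbalanced edges of the current
tree in a linked list, which changes only at $E(K)$ and $E(R)$.
\end{proof}

\section{Correctness of Balancing Batches}\label{sec:batch}

This section proves the following approximate version of the circulation problem.

\begin{theorem}\label{thm:balance}
The procedure \textsc{Balance} of Algorithm~\ref{alg:balance} runs in
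$\Ot(m^{1+1/r})$ time. If some state $\xx^*$ is a circulation, then with probability
at least $1/2$ it returns a circulation $\ff$ with $\lo/2\le\ff\le3\cc/2$.
\end{theorem}

The parameters are
\[
A=(2^r+2)\alpha,\qquad \eps=\frac1{4A^r},\qquad
k=\left\lceil\Bigl(\frac{16m\ln\Lambda}{\eps^2}\Bigr)^{1/r}\right\rceil,\qquad
L=\lceil\log_2(\Lambda+1)\rceil,\qquad p_j=\frac{2^{j-1}}{2^L-1}.
\]
Thus $1/\eps$ and $L$ are $\Ot(1)$, and $m\le k^r\le\Ot(m)$. The weights
$p_1,\dots,p_L$ sum to $1$, with $p_1\le1/\Lambda$ and $p_L\ge1/2$.

A call to \textsc{Batch} either makes many steps and returns $\bot$, or returns an
average of past states. It leaves the tree as it found it. For $i<r$, the tree on
entry to $\textsc{Batch}(i)$ is a cut tree for the current state $\xx$. For $i=r$ it
is $T_0$. This explains the choice of $D$ in line~\ref{line:D}.

\begin{algorithm}[ht]
\caption{Finding a circulation by nested batches of steps.\label{alg:balance}}
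\Globals{}{
 $\xx$: the current state, initially $\cc$.\;
 The data structure of Theorem~\ref{thm:tree}, initially holding $T_0$.\;
}
\Proc{$\textsc{Step}(g)$}{
 $\zzeta\leftarrow\frac\eps2\sign(\rho_g)\cdot\textsc{Sample}(g)$.\;
 If $\zeta_e\ne0$ for an edge $e$, set $x_e$ to the point of $[\ell_e,c_e]$ nearest to
 $x_e/(1+\zeta_e)$.\;
}
\Proc{$\textsc{Batch}(i)$}{
 \If{$i=0$}{
  If $\textsc{Locate}()$ finds an edge $g$, call $\textsc{Step}(g)$ and return $\bot$.
  Otherwise return $\xx$.\;
 }
 \Rep{$k$}{
  \For{$j=1,\dots,L$}{
   Let $D$ be $E$ if $i=r$, and otherwise the set of edges changed since this call
   began.\label{line:D}\;
   $\textsc{Refresh}(\xx,D)$; \ $\zz^{(j)}\leftarrow\textsc{Batch}(i-1)$; \
   $\textsc{Undo}()$.\;
  }
  If no $\zz^{(j)}$ is $\bot$, return $\sum_{j=1}^Lp_j\zz^{(j)}$.\label{line:avg}\;
 }
 Return $\bot$.\;
}
\Proc{$\textsc{Balance}(G,\lo,\cc)$}{
 $\zz\leftarrow\textsc{Batch}(r)$. If $\zz=\bot$, report failure.\;
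 Compute $\pphi$ by Theorem~\ref{thm:static}(b), with $N=m$, weights $\zz/4$ and demand
 $\mB^\top\zz$.\;
 Return $\zz-\pphi$.\;
}
\end{algorithm}

\subsection{Bounding the Number of Steps}

\begin{lemma}\label{lem:count}
A call to $\textsc{Batch}(i)$ makes at most $(kL)^i$ steps. If it returns $\bot$, it
makes at least $k^i$ steps.
\end{lemma}
\begin{proof}
This is clear for $i=0$. For $i\ge1$ there are at most $kL$ subcalls, and if the result
is $\bot$, then each of the $k$ repetitions contains a subcall that returned $\bot$.
\end{proof}

\begin{lemma}[Potential decrease]\label{lem:drift}
If some state $\xx^*$ is a circulation, then the total number $\tau$ of steps satisfies
$\E[\tau]\le4m\eps^{-2}\ln\Lambda$.
\end{lemma}
\begin{proof}
Define
\[
\Phi(\xx)=\sum_{e\in E}\Bigl(\frac{x^*_e}{x_e}+\ln x_e\Bigr).
\]
The term of $e$ is decreasing for $x_e\le x^*_e$ and increasing for $x_e\ge x^*_e$. So
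moving $x_e$ to the nearest point of $[\ell_e,c_e]$ never increases $\Phi$. Moreover,
$\Phi$ is minimized at $\xx^*$, and
$\Phi(\cc)-\Phi(\xx^*)\le\sum_e\ln(c_e/x^*_e)\le m\ln\Lambda$.

Condition on everything before a call to $\textsc{Step}(g)$. The tree is a cut tree for
the current $\xx$, and $g$ is unbalanced. By \eqref{eq:sampler} we have
$|\rho_g|\le w_g$, so $w_g>0$. The vector $\zzeta$ has at most one nonzero entry, of size
at most $\eps/2$. Since $-\ln(1+\theta)\le-\theta+\theta^2$ for $|\theta|\le1/2$, the
step changes $\Phi$ by at most
\[
\sum_e\Bigl(\zeta_e\frac{x^*_e}{x_e}-\ln(1+\zeta_e)\Bigr)
\le\sum_e\zeta_e\,\frac{x^*_e-x_e}{x_e}+\frac{\eps^2}4 .
\]
By \eqref{eq:sampler}, and because $(\cchi^g)^\top\xx^*=0$, the expectation of the right
side is
\[
\frac{\eps\sign(\rho_g)}{2w_g}\,(\cchi^g)^\top(\xx^*-\xx)+\frac{\eps^2}4
=-\frac{\eps|\rho_g|}{2w_g}+\frac{\eps^2}4\le-\frac{\eps^2}4 .
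\]
So the $j$-th step contributes at most $-\frac{\eps^2}4\Pr[\tau\ge j]$ to the expected
total change in $\Phi$. Summing over $j\le(kL)^r$ gives
$\frac{\eps^2}4\E[\tau]\le m\ln\Lambda$.
\end{proof}

\subsection{Averaging Away Stale Weights}

\begin{lemma}[Averages are balanced]\label{lem:average}
Assume that no refresh fails. Suppose that $\textsc{Batch}(i)$ is entered with a tree of
quality $\uu$, ends in the state $\xx^{\mathrm{end}}$, and returns $\zz\ne\bot$. Then
$\zz$ is a state, and
\begin{enumerate}
\item $\xx^{\mathrm{end}}\le2^i\zz$, \label{item:end}
\item $\mB^\top\zz$ is $\eps A^i(\uu+\zz)$-routable. \label{item:route}
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $i$. If $i=0$, then $\zz=\xx^{\mathrm{end}}$ and no tree edge is
unbalanced. So $|(\mB^\top\zz)(V_g)|=|\rho_g|\le\eps w_g$ for all $g$, and
$\mB^\top\zz$ is $\eps\uu$-routable by the definition of quality.

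Let $i\ge1$, and consider the repetition that returns
$\zz=\sum_jp_j\zz^{(j)}$ in line~\ref{line:avg}. As an average of states, $\zz$ is a
state. Let $\xx^{(j-1)}$ and $\xx^{(j)}$ be the states before and after the $j$-th
subcall. By induction $\xx^{(j)}\le2^{i-1}\zz^{(j)}$ for $1\le j\le L$.
Item~\ref{item:end} follows, because $\xx^{\mathrm{end}}=\xx^{(L)}$ and $p_L\ge1/2$.

By Theorem~\ref{thm:tree}, the $j$-th subcall is entered with a tree of quality
$\alpha(2\uu+\xx^{(j-1)})$. We apply item~\ref{item:route} to each subcall and average.
This shows that $\mB^\top\zz$ is routable with the capacities
\begin{equation}\label{eq:caps}
\eps A^{i-1}\Bigl(2\alpha\uu+\alpha\sum_{j=1}^Lp_j\xx^{(j-1)}+\zz\Bigr).
\end{equation}
For $j=1$ we have $p_1\xx^{(0)}\le\cc/\Lambda\le\lo\le\zz$. For $j\ge2$ we have
$p_j\xx^{(j-1)}\le2^ip_{j-1}\zz^{(j-1)}$, and these terms add up to at most $2^i\zz$.
So the bracket in \eqref{eq:caps} is at most
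$2\alpha\uu+(2^i+2)\alpha\zz\le A(\uu+\zz)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balance}]
We treat correctness first and runtime second.

\paragraph{Correctness.}
By Lemmas~\ref{lem:count} and~\ref{lem:drift} and Markov's inequality,
$\textsc{Batch}(r)$ returns $\bot$ with probability at most $\E[\tau]/k^r\le1/4$. There
are at most $r(kL)^r=\Ot(m)$ refreshes. Each runs a static algorithm with fresh
randomness, so it fails with probability at most $m^{-2}$ whatever came before. Hence,
with probability at least $1/2$, we have $\zz\ne\bot$ and no call to
Theorem~\ref{thm:static} fails.

In that event, Lemma~\ref{lem:average} with $i=r$ and $\uu=\zero$ shows that
$\mB^\top\zz$ is $(\zz/4)$-routable. So $\mB^\top\pphi=\mB^\top\zz$ and
$|\pphi|\le\zz/2$. Thus $\ff=\zz-\pphi$ is a circulation with
$\lo/2\le\zz/2\le\ff\le3\zz/2\le3\cc/2$.

\paragraph{Runtime.}
We keep a log of all steps, with the old and new value of the changed entry. For
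$1\le i\le r$ there are at most $(kL)^{r-i}$ calls to $\textsc{Batch}(i)$, and each
makes at most $kL$ refreshes. In these $|D|\le(kL)^i$, by Lemma~\ref{lem:count} if
$i<r$ and because $m\le k^r$ if $i=r$. Reading $D$ off the log, refreshing and undoing
therefore take $\Ot((kL)^i)$ time. Each level costs
$\Ot((kL)^{r+1})=\Ot(m^{1+1/r})$ in total. Each of the $\Ot(m)$ calls to
$\textsc{Batch}(0)$ takes $\Ot(1)$ time.

The vectors returned by \textsc{Batch} are not written out. Each is an average of at
most $L^r=\Ot(1)$ past states, and is stored as a list of coefficients and positions in
the log. We form the final $\zz$ by replaying the log, in $\Ot(m)$ time. The computation
of $\pphi$ is cut off after its $\Ot(m)$ time bound.
\end{proof}

\section{Finding the Maxflow with Balanced Circulations}\label{sec:main}

The remaining reductions are standard.

\begin{lemma}\label{lem:approx}
Consider a directed graph with $O(m)$ edges, integer capacities in $[1,m]$, and maximum
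$s$-$t$ flow value $F^*\in[1,m]$. In $\Ot(m^{1+1/r})$ time we can find a feasible
integral $s$-$t$ flow whose value is at least $F^*/12$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
Add an edge $e_0=(t,s)$, and let $G$ be the strongly connected component of $s$. It
contains $e_0$ and every $s$-$t$ path. Let $M$ be its number of edges. For each power of
two $F$ with $1\le F\le m$, run \textsc{Balance} on $G$ with the bounds
\[
[\ell_{e_0},c_{e_0}]=[F/2,\,F],\qquad
[\ell_e,c_e]=[1/(2M),\,\text{capacity of }e]\quad\text{for }e\ne e_0 .
\]
Here $\Lambda=O(m^2)$. Discard any output that is not a circulation between $\lo/2$ and
$3\cc/2$. For each remaining output $\ff$, the circulation $\frac23\ff$ obeys the
capacities and puts at least $F/6$ on $e_0$. Lemma~\ref{lem:round} turns it into a
feasible integral $s$-$t$ flow of value at least $F/6$. Return the best flow found, or
zero if there is none.

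It suffices to show that some state is a circulation when $F^*/2<F\le F^*$. Let $\yy$ be
a feasible flow of value $F$ made of $s$-$t$ paths, closed into a circulation by $e_0$.
Choose a directed cycle through each edge of $G$, and let $\yy'$ be the average of these
$M$ cycles, so that $1/M\le y'_e\le1$ for all $e$. Every $c_e$ is at least $1$, so
$\lo\le(\yy+\yy')/2\le\cc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use capacity scaling~\cite{Gab85}, revealing the capacities one bit per phase from
the most significant bit down. A phase starts by doubling the previous maximum flow.
The result is feasible. It is within $m$ of optimal, because it leaves at most one unit
of residual capacity on each edge crossing the previous minimum cut. So the residual
maxflow value is at most $m$ throughout the phase, and truncating residual capacities to
$m$ does not change it.

While the residual graph has an $s$-$t$ path, we apply Lemma~\ref{lem:approx} to the
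truncated residual graph and augment by the result. Call this a round. The flow stays
feasible and integral, and each phase ends with a maximum flow, so the output is always
correct.

Whatever came before, a round multiplies the residual maxflow value by at most $11/12$
with probability at least $1/2$. This can happen only $O(\log m)$ times in each of the
$O(\log U)$ phases. By a Chernoff bound there are $O(\log m\log U)$ rounds in all with
high probability, and each takes $\Ot(m^{1+1/r})$ time.
\end{proof}

{\small
\begin{thebibliography}{KMPS26}

\bibitem[AMV21]{AMV21}
K.~Axiotis, A.~M\k{a}dry, and A.~Vladu.
Faster sparse minimum cost flow by electrical flow localization. FOCS 2021.

\bibitem[BCK+24]{BCK24}
J.~van~den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, M.~Probst Gutenberg, and
S.~Sachdeva. Almost-linear time algorithms for decremental graphs: Min-cost flow and
more via duality. FOCS 2024. arXiv:2407.10830.

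\bibitem[BGJ+22]{BGJ22}
J.~van~den Brand, Y.~Gao, A.~Jambulapati, Y.~T. Lee, Y.~P. Liu, R.~Peng, and A.~Sidford.
Faster maxflow via improved dynamic spectral vertex sparsifiers. STOC 2022.

\bibitem[CGH+20]{CGH20}
L.~Chen, G.~Goranci, M.~Henzinger, R.~Peng, and T.~Saranurak.
Fast dynamic cuts, distances and effective resistances via vertex sparsifiers.
FOCS 2020. arXiv:2005.02368.

\bibitem[CKL+22]{CKL22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022. arXiv:2203.00671.

\bibitem[EMPS16]{EMPS16}
A.~Ene, G.~Miller, J.~Pachocki, and A.~Sidford.
Routing under balance. STOC 2016. arXiv:1603.09009.

\bibitem[Gab85]{Gab85}
H.~N. Gabow. Scaling algorithms for network problems.
\emph{J. Comput. Syst. Sci.}, 31(2):148--168, 1985.

\bibitem[GK95]{GK95}
M.~D. Grigoriadis and L.~G. Khachiyan.
A sublinear-time randomized approximation algorithm for matrix games.
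\emph{Oper. Res. Lett.}, 18(2):53--58, 1995.

\bibitem[GLP21]{GLP21}
Y.~Gao, Y.~P. Liu, and R.~Peng.
Fully dynamic electrical flows: Sparse maxflow faster than Goldberg-Rao.
FOCS 2021. arXiv:2101.07233.

\bibitem[Gor19]{Gor19}
G.~Goranci. Dynamic graph algorithms and graph sparsification: New techniques and
connections. PhD thesis, 2019. arXiv:1909.06413.

\bibitem[GR98]{GR98}
A.~V. Goldberg and S.~Rao. Beyond the flow decomposition barrier.
\emph{J. ACM}, 45(5):783--797, 1998.

\bibitem[KMPS26]{KMPS26}
R.~Kyng, S.~Meierhans, M.~Probst Gutenberg, and A.~Sulser.
A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles.
arXiv:2609.23852, 2026.

\bibitem[KP15]{KP15}
D.~Kang and J.~Payor. Flow rounding. arXiv:1507.08139, 2015.

\bibitem[Li26]{Li26}
J.~Li. Balancing weights, directed sparsification, and augmenting paths.
arXiv:2604.14633, 2026.

\bibitem[LNPS23]{LNPS23}
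J.~Li, D.~Nanongkai, D.~Panigrahi, and T.~Saranurak.
Near-linear time approximations for cut problems via fair cuts.
SODA 2023. arXiv:2203.00751.

\bibitem[LRW25]{LRW25}
J.~Li, S.~Rao, and D.~Wang. Congestion-approximators from the bottom up.
SODA 2025. arXiv:2407.04976.

\bibitem[LW26]{LW26}
J.~Li and A.~Wice. Maximum flow without the outer IPM. arXiv:2608.17384, 2026.

\bibitem[Pen16]{Pen16}
R.~Peng. Approximate undirected maximum flows in $O(m\polylog(n))$ time.
SODA 2016. arXiv:1411.7631.

\bibitem[RST14]{RST14}
H.~R\"acke, C.~Shah, and H.~T\"aubig.
Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.

\bibitem[She13]{She13}
J.~Sherman. Nearly maximum flows in nearly linear time. FOCS 2013. arXiv:1304.2077.

\bibitem[ST83]{ST83}
D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees.
\emph{J. Comput. Syst. Sci.}, 26(3):362--391, 1983.

\end{thebibliography}
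}

\appendix
\section{Table of Variables}\label{app:var}

\begin{center}
\begin{tabular}{|l|l|l|}\hline
\textbf{Parameter} & \textbf{Meaning} & \textbf{Size}\\\hline
$r$ & Number of levels of batches & constant\\\hline
$\alpha$, $h$ & Approximation factor and depth of a static tree & $\Ot(1)$\\\hline
$\Lambda$ & Bound on $\max_ec_e/\min_e\ell_e$ & $m^{O(1)}$\\\hline
$A$ & Loss in routability per level & $\Ot(1)$\\\hline
$\eps$ & Threshold for an unbalanced edge & $1/\Ot(1)$\\\hline
$L$ & Number of subcalls that are averaged & $O(\log m)$\\\hline
$k$ & Number of repetitions in a batch & $\Ot(m^{1/r})$\\\hline
\end{tabular}
\end{center}

\end{document}
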